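\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\Cyl}{\mathbf C}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Plateau problem with $C^1$ boundary]
{The oriented Plateau problem with $C^1$ boundary:\\ minimizers of infinite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the boundary regularity theorem of Hardt and Simon, which holds for boundaries of class $C^{1,\alpha}$ with any $\alpha>0$, is false for boundaries of class $C^1$. There is a $C^1$ Jordan curve in $\R^3$ such that every area-minimizing current spanning it has infinite genus and a boundary singular set of Hausdorff dimension one. As a consequence, in every dimension the boundary singular set of an area-minimizing hypersurface with $C^1$ boundary may have the dimension of the boundary itself. We also construct a $C^1$ Jordan curve on the unit sphere of $\R^4$ all of whose minimizers have infinite genus. Thus Allard's regularity theorem for boundaries on a uniformly convex barrier fails in the class $C^1$ as well.
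\end{abstract}

\maketitle

\section{Introduction and Statement of Main Results}\label{S1}

Let $\Gamma$ be an oriented rectifiable Jordan curve in $\R^{2+m}$, $m\ge1$, and consider the oriented Plateau problem
\begin{equation}\label{plateau}
\text{minimize }\ \mathbf M(T)\ \text{ among integral $2$-currents $T$ with }\ \partial T=\cur{\Gamma}.
\end{equation}
Solutions exist by the work of Federer and Fleming \cite{FF}, and we call them \emph{minimizers for} $\Gamma$. Denote by $\Reg T$ the set of points of $\spt T\setminus\spt\partial T$ near which $\spt T$ is a smooth embedded surface. This surface is oriented by $T$. A boundary point is \emph{regular} if, in some neighborhood of it, $\spt T$ is contained in an embedded $C^1$ submanifold of the same dimension as $T$. Otherwise it is \emph{singular}.

When $m=1$, the theorem of Hardt and Simon \cite{HS} asserts that every boundary point is regular, provided the boundary is of class $C^{1,\alpha}$ for some $\alpha>0$. In particular, the minimizers for a $C^{1,\alpha}$ Jordan curve in $\R^3$ have finite genus. A regular point need not have density $1/2$. Two concentric circles in a plane, with the same orientation, bound the sum of two discs, and along the inner circle the tangent cone is congruent to
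\begin{equation}\label{cone}
\mathbf P:=2\cur{\{x\in\R^2:x_2>0\}}+\cur{\{x\in\R^2:x_2<0\}}.
\end{equation}
At the other end of the regularity scale, Fleming \cite{F56} found in 1956 a rectifiable Jordan curve in $\R^3$ for which the least area is not attained by any surface of finite topological type.

Our purpose is to decide the endpoint case $\alpha=0$, in which $\Gamma$ is an embedded $C^1$ submanifold. Such a curve is uniformly close to a line at all small scales, so its blow-ups are the same as those of a smooth curve. Nevertheless, both the regularity and the finiteness of the genus fail.

\begin{theorem}\label{main}
There exist a Jordan curve $\Gamma\subset\R^3$, which is an embedded $C^1$ submanifold, and a compact set $E\subset\Gamma$ of Hausdorff dimension $1$, such that $\Gamma\setminus E$ is of class $C^\infty$ and every minimizer $T$ for $\Gamma$ has the following properties.
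\begin{enumerate}
\item[(a)] For every open set $W$ meeting $E$, the surface $W\cap\Reg T$ has infinite genus.
\item[(b)] The set of singular boundary points of $T$ is exactly $E$.
\item[(c)] At each point of $E$, the current $T$ has the unique tangent cone $\mathbf P$.
\end{enumerate}
\end{theorem}

The failure is topological: by (a), no neighborhood in $\spt T$ of a point of $E$ is homeomorphic to a subset of the plane. By (c), it cannot be detected from tangent cones. Taking products gives the corresponding statement for hypersurfaces.

\begin{corollary}\label{cor}
For each $n\ge2$ there is an area-minimizing locally integral $n$-current in $\R^{n+1}$ whose boundary is a connected, properly embedded $C^1$ submanifold of multiplicity one, and whose boundary singular set has Hausdorff dimension $n-1$.
\end{corollary}

In higher codimension, the basic sufficient condition for boundary regularity is due to Allard \cite{A75}: if a smooth boundary lies on the boundary of a uniformly convex set, then all its points are regular, with density $1/2$. This theorem does not extend to the class $C^1$ either.

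\begin{theorem}\label{sphere}
There exist a Jordan curve $\Gamma$ in the unit sphere of $\R^4$, which is an embedded $C^1$ submanifold, and a point $X_0\in\Gamma$, with the following property. For every minimizer $T$ for $\Gamma$ and every open set $W\ni X_0$, the surface $W\cap\Reg T$ has infinite genus. Moreover, $X_0$ is a singular boundary point of $T$, of density $3/2$.
\end{theorem}

The proofs use compactness, and they give no explicit modulus of continuity for the tangent of $\Gamma$. We do not decide whether the singular set can have positive length.

Let us describe the construction. A minimizer close to $\mathbf P$ looks like a half-plane attached to $\Gamma$, together with a full sheet. The full sheet is free to move away from $\Gamma$, and it must be prevented from doing so at every scale. Two tools, established in \S\ref{S3}, accomplish this.

The first is a pinning effect, Theorem~\ref{pin}. If $\Gamma$ oscillates vertically, with any fixed positive slope and a sufficiently short wavelength, then the sheets reconnect through a row of handles, and all of them are held at the height of $\Gamma$. This requires the sheets to be very flat compared with the slope of the oscillation. For a $C^1$ curve that slope tends to zero at small scales, so the flatness of the sheets has to improve.

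The improvement comes from the second tool, Theorem~\ref{decay}. If the horizontal projection of $\Gamma$ twists slightly back and forth about a point, then a subharmonic function vanishing on it decays faster than linearly on both sides of the curve at once. In \S\ref{S4} the two tools are combined into one inductive step, which is then iterated along a Cantor set. Preliminary lemmas are proved in \S\ref{S2}, and the classical theorems that we use are stated in Appendix~\ref{App}.

We end this section with some comments on the literature. At boundary points of density $1/2$, Allard's theorem \cite{A75} was extended to $C^{1,\alpha}$ boundaries by Bourni \cite{B}, and Duzaar and Steffen \cite{DS} treated almost minimizers under Dini-type conditions. Boundaries of higher multiplicity are studied in \cite{DNS,Fl,FR}, and \cite{DL} surveys the subject. All of these regularity results assume more than continuity of the tangent.

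Among counterexamples, the closest to Theorem~\ref{main} is Fleming's, mentioned above. In codimension two, De Lellis, De Philippis, Hirsch, and Massaccesi \cite{DDHM} found a smooth boundary in $\R^4$ with a singular set of dimension one. De Lellis, De Philippis, and Hirsch \cite{DDH} found a smooth curve bounding a minimizer of infinite topology, for a smooth metric on $\R^4$ close to the Euclidean one. By \cite{HS} and \cite{A75}, smooth examples of this kind cannot exist in the settings of Theorems~\ref{main} and \ref{sphere}. As far as we know, no $C^1$ example had been given in either setting.

The fact that oscillation of a curve reduces the product of the harmonic measures of its two sides is classical; see Bishop, Carleson, Garnett, and Jones \cite{BCGJ}. We derive the version needed here by Ahlfors' length--area method. Lemma~\ref{max} is a form of the maximum principle for stationary varifolds \cite{W}, with comparison functions in the spirit of Savin \cite{Sa}.

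\section{Notation and Preliminary Lemmas}\label{S2}

From now on $m\in\{1,2\}$. Points of $\R^{2+m}$ are written $X=(x,y)\in\R^2\times\R^m$, and $\Pi(x,y):=x$. We let $e_1$ be the first basis vector of $\R^m$ and identify $\R^3$ with $\R^2\times\R e_1$. Planes of the form $\R^2\times\{y\}$ are called horizontal. The open disc of center $p$ and radius $r$ in $\R^2$ is $D_r(p)$, and $\Cyl_r(p):=D_r(p)\times\R^m$. The center is omitted when it is the origin, and a real number $c$ used as a center stands for $(c,0)$.

For currents and varifolds we follow \cite{S}, writing $\|T\|$ for the mass measure. A locally integral current $T$ is \emph{area-minimizing} if $\|T\|(W)\le\|T+Z\|(W)$ for every bounded open set $W$ and every integral cycle $Z$ compactly supported in $W$. We call $T'$ a \emph{part} of $T$ if $\|T\|=\|T'\|+\|T-T'\|$. By the triangle inequality, a part of an area-minimizing current is area-minimizing.

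A \emph{Kuratowski graph} will mean a set homeomorphic to the complete bipartite graph $K_{3,3}$. It does not embed in the plane. Hence an orientable surface containing $k$ disjoint Kuratowski graphs has genus at least $k$.

\begin{lemma}\label{max}
Let $T$ be an area-minimizing $2$-current, let $\ell$ be an affine function on $\R^m$, and let $b$ be a smooth function on an open set $O\subset\R^2$ with $\Delta b<0$ and $\|D^2b\|\le2K$. Then the restriction to $\spt T$ of
\[
\varphi(x,y):=\ell(y)-b(x)+K|y|^2
\]
has no local maximum in $\Pi^{-1}(O)\setminus\spt\partial T$.
\end{lemma}

\begin{proof}
Given a $2$-plane $P$, let $B$ be the upper left $2\times2$ block of the orthogonal projection onto $P$. Then $0\le B\le I$, and the lower right block has trace $\tr(I-B)$. Thus
\[
\tr_PD^2\varphi=-\Delta b+\tr\big((I-B)(D^2b+2KI)\big)\ge-\Delta b>0 .
\]
Suppose that $X_0$ is a local maximum. Subtracting a small multiple of $|X-X_0|^2$ makes the maximum strict and keeps these traces positive near $X_0$. For $c$ slightly smaller than $\varphi(X_0)$, the field $(\varphi-c)_+^2\nabla\varphi$, localized to a small ball about $X_0$, is admissible in the first variation formula. Its tangential divergence is at least $(\varphi-c)_+^2\tr_PD^2\varphi$, which has positive integral. This contradicts stationarity.
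\end{proof}

We shall use the standard logarithmic cut-off. For $R\ge2$, let $\zeta_R$ be a smooth function on $\R^2$, equal to $1$ on $D_R$, compactly supported in $D_{R^2}$, and satisfying $|\nabla\zeta_R|\le C/(|x|\log R)$. Summing over dyadic annuli gives
\begin{equation}\label{log}
\int|\nabla\zeta_R(x)|^2\,d\nu\le\frac{C\Lambda}{\log R}
\qquad\text{if }\ \nu(\Cyl_r)\le\Lambda r^2\ \text{ for all }r\ge1 .
\end{equation}

\begin{lemma}\label{parab}
Let $V$ be a rectifiable $2$-varifold supported in $\{|y|\le H\}$, with $\|V\|(\Cyl_r)\le\Lambda r^2$ for $r\ge1$. Let $e\in\R^m$ be a unit vector, and suppose that $V$ is stationary in a neighborhood of $\{e\cdot y\ge c\}$. Then $(0,e)$ is normal to $V$ at almost every point of $\{e\cdot y>c\}$.

In particular, a connected, properly embedded minimal surface without boundary, with bounded height and quadratic area growth, is a horizontal plane.
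\end{lemma}

\begin{proof}
Put $w:=(e\cdot y-c)_+$, and let $e^\top$ be the tangential part of $(0,e)$. Testing with the field $\zeta_R^2w^2(0,e)$ and using the Cauchy--Schwarz inequality, we get
\[
\int\zeta_R^2\,w\,|e^\top|^2\,d\|V\|\le\int w^3|\nabla\zeta_R|^2\,d\|V\| .
\]
The right-hand side tends to zero as $R\to\infty$, by \eqref{log}. For the last assertion, take $c<-H$ and let $e$ vary.
\end{proof}

The next definition describes the configuration that will be reproduced from one scale to the next.

\begin{definition}\label{flat}
Let $h>0$. An area-minimizing integral $2$-current $T$ is \emph{$h$-flat, with boundary data $(G,F)$}, if $(G,F):(-1,1)\to\R\times\R^m$ is $1$-Lipschitz and
\begin{enumerate}
\item[(i)] in $\Cyl_1$, the current $\partial T$ is the curve $t\mapsto(t,G(t),F(t))$, with multiplicity one;
\item[(ii)] in $D_1$, one has $\Pi_\#T=2\cur{\{x_2>G(x_1)\}}+\cur{\{x_2<G(x_1)\}}$;
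\item[(iii)] $|y|\le h$ on $\spt T\cap\Cyl_1$, and $\|T\|(\Cyl_1)\le8$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{mass}
If $T$ is $h$-flat, $D_R(p)\subset D_1$, and $0<r<R$, then
\begin{equation}\label{massbound}
\|T\|(\Cyl_r(p))\le2\pi(r+2h)^2+8e^{-(R-r)/h}.
\end{equation}
\end{lemma}

\begin{proof}
Let $T'$ be any area-minimizing integral current supported in $\{|y|\le h\}$. Add to $\Pi_\#T'$ the wall swept out by $\partial T'$ under the homotopy $(x,y)\mapsto(x,\tau y)$, $0\le\tau\le1$. The sum has boundary $\partial T'$, so
\begin{equation}\label{wall}
\mathbf M(T')\le\mathbf M(\Pi_\#T')+h\,\mathbf M(\partial T').
\end{equation}
Apply this to the restriction of $T$ to $\Cyl_s(p)$, and call its mass $\mathfrak m(s)$. The boundary curve has length at most $4s$ in $\Cyl_s(p)$. By the slicing inequality,
\[
\mathfrak m(s)\le2\pi s^2+4hs+h\,\mathfrak m'(s)\qquad\text{for a.e. }s\in(0,R).
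\]
As $\mathfrak m$ is nondecreasing, we may multiply by $e^{-s/h}$ and integrate to obtain
\[
\mathfrak m(r)\le e^{-(R-r)/h}\mathfrak m(R)+\frac1h\int_r^\infty e^{-(s-r)/h}(2\pi s^2+4hs)\,ds .
\]
The last term equals $2\pi(r^2+2rh+2h^2)+4h(r+h)$, which is at most $2\pi(r+2h)^2$.
\end{proof}

\section{Tools for Pinning and Decay}\label{S3}

This section contains the two results on which the construction rests. Their proofs are independent of each other.

\begin{theorem}[Tool for Pinning]\label{pin}
Let $A,\kappa,H>0$ and $\vartheta\in\R$, and let $\gamma$ be the curve $t\mapsto(t,0,A\sin(\kappa t+\vartheta)e_1)$, $t\in\R$. Suppose that $S$ is an area-minimizing $2$-current in $\R^{2+m}$ such that
\begin{equation}\label{class}
\begin{gathered}
\partial S=\cur{\gamma},\qquad \Pi_\#S=\mathbf P,\qquad \spt S\subset\{|y|\le H\},\\
\|S\|(\Cyl_r(p))\le2\pi(r+2H)^2\quad\text{for all }p\in\R^2,\ r>0 .
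\end{gathered}
\end{equation}
Then:
\begin{enumerate}
\item[(a)] $\spt S\subset\R^2\times[-A,A]e_1$;
\item[(b)] $M:=\spt S\setminus\gamma$ is a connected smooth surface, on which $S$ has multiplicity one;
\item[(c)] $M$ contains a Kuratowski graph.
\end{enumerate}
\end{theorem}

\begin{theorem}[Tool for Decay]\label{decay}
Let $\varepsilon,d\in(0,1)$. There exist numbers $0<\rho<\sigma\le1/32$ and a function $g$ with the following properties. Let $c_1,\dots,c_N$ be the points of $4\sigma\mathbb Z\cap[-\frac14,\frac14]$, and set
\begin{equation}\label{U}
U:=(-1,1)\setminus\bigcup_{i=1}^N[c_i-\rho,c_i+\rho].
\end{equation}
Then $N\rho^d\ge1$, $g\in C_0^\infty(U)$, and $|g'|\le\varepsilon$. Moreover, every subharmonic function $u:D_1\to[0,1]$ that vanishes on $\{(t,g(t)):t\in U\}\cap D_1$ satisfies
\begin{equation}\label{lin}
u\le\rho/8\quad\text{on }\ \overline{D_\rho(c_i)},\qquad 1\le i\le N .
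\end{equation}
\end{theorem}

We prepare for the proof of Theorem~\ref{pin} by ruling out detached sheets. The point is that a two-dimensional plane can be translated, on as large a region as we please, at an arbitrarily small cost in area.

\begin{lemma}\label{slide}
Let $\gamma$ be as in Theorem~\ref{pin}. Let $S_0$ be a locally integral current of bounded height, supported in $\R^3$, with $\partial S_0=\cur\gamma$. Let $P_0\subset\R^{2+m}$ be a horizontal plane, with either orientation, such that $\|S_0+\cur{P_0}\|=\|S_0\|+\|\cur{P_0}\|$. Then $S_0+\cur{P_0}$ is not area-minimizing.
\end{lemma}

\begin{proof}
Write $P_0=\R^2\times\{y_0\}$. Choose $y_1\in(-A,A)e_1$ so that $P_1:=\R^2\times\{y_1\}$ is $\|S_0\|$-null, and orient $P_1$ like $P_0$. The support of $S_0+\cur{P_1}$ contains both $P_1$ and $\gamma$, and these cross transversally. Near a crossing point they cannot lie in one $C^1$ surface. By Theorem~\ref{HS}, the current $S_0+\cur{P_1}$ is not area-minimizing. So there are $\eta>0$ and a compactly supported integral cycle $Z$ such that, for all large $R$,
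\[
\|S_0+\cur{P_1}+Z\|(\Cyl_R)\le\|S_0\|(\Cyl_R)+\pi R^2-\eta .
\]

Let $\Sigma_R$ be the graph of $y_0+\zeta_R(x)(y_1-y_0)$, oriented like $P_0$. It agrees with $P_1$ in $\Cyl_R$ and with $P_0$ outside a compact subset of $\Cyl_{R^2}$. Consequently,
\[
\|S_0+\cur{\Sigma_R}+Z\|(\Cyl_{R^2})\le\|S_0\|(\Cyl_{R^2})+\pi R^4-\eta+\frac{|y_1-y_0|^2}2\int_{\R^2}|\nabla\zeta_R|^2\,dx .
\]
For large $R$ the right-hand side is less than $\|S_0+\cur{P_0}\|(\Cyl_{R^2})$. Since $\cur{\Sigma_R}-\cur{P_0}+Z$ is a cycle compactly supported in $\Cyl_{R^2}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pin}]
\emph{Proof of (a).} Put $J:=[-A,A]e_1$. If $y_0\notin J$, the unit vectors $e$ with $e\cdot y_0>\max_{y\in J}e\cdot y$ span $\R^m$. Lemma~\ref{parab} therefore shows that the tangent planes of $S$ are horizontal almost everywhere in $\R^2\times(\R^m\setminus J)$.

In this open set, $S$ is thus the product of a signed measure and a constant horizontal $2$-vector. Since $S$ has no boundary there, the measure is invariant under translations in $x$. So it has the form $dx\otimes\nu$. The density of $\|S\|$ at $(x,y)$ is then $|\nu|(\{y\})$, and it is at least $1$ on the support. In view of the mass bound in \eqref{class}, it follows that
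\[
S=S_0+\sum_i k_i\cur{P_i}.
\]
Here $S_0$ is the restriction of $S$ to $\R^2\times J$, the sum is finite, the $k_i$ are positive integers, and the $P_i$ are distinct oriented horizontal planes disjoint from $\R^2\times J$. If the sum were not empty, $S_0+\cur{P_1}$ would be a part of $S$, contrary to Lemma~\ref{slide}.

\smallskip
\emph{Proof of (b).} By (a), $S$ is area-minimizing in $\R^3$, so $M$ is smooth by Theorem~\ref{interior}. The integer $Q$ in Theorem~\ref{HS} is locally constant along $\gamma$, hence constant. If $Q\ge2$, then $\spt S$ is a properly embedded minimal surface without boundary. By Lemma~\ref{parab} its components are horizontal planes, which is impossible because one of them contains $\gamma$.

So $Q=1$, and $\spt S$ is a surface with boundary $\gamma$. A component not containing $\gamma$ would be a horizontal plane by Lemma~\ref{parab}, and Lemma~\ref{slide} excludes this. Hence $\spt S$ is connected, and so is its interior $M$. The multiplicity is constant on $M$, and equals one near $\gamma$.

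\smallskip
\emph{Proof of (c).} By Theorem~\ref{interior}, the second fundamental form of $M$ is bounded by $C/|x_2|$. It follows that, for $R_0$ large, $M$ has no vertical tangent vector in $\{|x_2|>R_0\}$. Indeed, along a geodesic of length $4H$ issuing in a vertical direction, the height would change by more than $2H$.

Over each of the half-planes $\{x_2>R_0\}$ and $\{x_2<-R_0\}$, the map $\Pi|_M$ is therefore a proper local diffeomorphism. So $M$ consists there of finitely many disjoint graphs over the whole half-plane. Since the multiplicity is one and $\Pi_\#S=\mathbf P$, there are at least two graphs over the first half-plane and at least one over the second. Fix three such graphs $\Sigma_1,\Sigma_2,\Sigma_3$.

We next show that these sheets are joined to each other at infinitely many places. Let $\tau_j\to\infty$ be multiples of $2\pi/\kappa$, and let $S_j$ be the translate of $S$ by $-\tau_j$ in the direction of $x_1$. By Theorem~\ref{compact}, a subsequence converges to an area-minimizing current $S'$ that again satisfies \eqref{class}. Part (b) applies to $S'$, so $M':=\spt S'\setminus\gamma$ is connected and has multiplicity one.

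Let $X_{ij}$ be the point of $\Sigma_i$ with $x_1=\tau_j$ and $|x_2|=2R_0$. Along a further subsequence, the translates of $X_{1j},X_{2j},X_{3j}$ converge to points of $M'$. Enclose these limits in a connected, relatively compact open subset of $M'$, and apply Theorem~\ref{compact}(c). We obtain $R>2R_0$ such that, for all large $j$, the three points $X_{ij}$ lie in a single component $O_j$ of
\[
M\cap\{|x_1-\tau_j|<R,\ |x_2|<R\}.
\]

The three curves $L_i:=\Sigma_i\cap\{|x_2|=R\}$ are disjoint. The set $O_j$ contains the portion of each $\Sigma_i$ on which $|x_1-\tau_j|<R$ and $|x_2|<R$. Hence there is an embedded tripod which lies in $O_j$, except for its three endpoints, and which has one endpoint on each $L_i$. Choose three indices $j$ for which the numbers $\tau_j$ are more than $2R$ apart. The corresponding tripods are disjoint. Together with the arcs of $L_1,L_2,L_3$ that join their endpoints, they form a Kuratowski graph.
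\end{proof}

We turn to the second tool.

\begin{proof}[Proof of Theorem~\ref{decay}]
\emph{Step 1: one twist.} We claim that for every $\eta>0$ there are $\rho_1\in(0,1)$ and $g_1\in C_0^\infty(\{\rho_1<|t|<1\})$, with $|g_1'|\le\varepsilon$, such that
\begin{equation}\label{twist}
u\le\eta\rho_1\quad\text{on }\overline{D_{\rho_1}}
\end{equation}
whenever $u:D_1\to[0,1]$ is subharmonic and vanishes on the graph of $g_1$ over $\{\rho_1<|t|<1\}$.

Identify $\R^2$ with $\mathbb C$. Fix a smooth, nonconstant, $2\pi$-periodic function $\alpha$ that vanishes near $0$ and satisfies $|\alpha|+|\alpha'|\le\varepsilon/2$. Let $L$ be a large multiple of $2\pi$, and put $\rho_1:=e^{-L}$. The arcs
\[
s\longmapsto\pm e^{-s+i\alpha(s)},\qquad 0<s<L,
\]
make the angle $\alpha-\arctan\alpha'$ with the real axis, and they lie on that axis near their ends. So they form the graph of a function $g_1$ of the required kind.

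Consider the periodic strip $\Omega:=\{s+i\phi:\ s\in\R,\ \alpha(s)<\phi<\alpha(s)+\pi\}$. Let $\Phi$ map $\Omega$ conformally onto $\{0<\operatorname{Im}z<\pi\}$, taking the ends $\pm\infty$ to $\pm\infty$. An automorphism of the straight strip that fixes both ends is a real translation. Hence there are $\mu>0$ and $C_0$ such that
\[
\Phi(z+2\pi)=\Phi(z)+2\pi\mu,\qquad |\operatorname{Re}\Phi(s+i\phi)-\mu s|\le C_0 .
\]
The image of each vertical cross-cut of $\Omega$ has length at least $\pi$. Computing the area of the image of one period, we find
\[
2\pi^2\mu=\int_0^{2\pi}\!\!\int_{\alpha(s)}^{\alpha(s)+\pi}|\Phi'|^2\,d\phi\,ds
\ge\frac1\pi\int_0^{2\pi}\Big(\int_{\alpha(s)}^{\alpha(s)+\pi}|\Phi'|\,d\phi\Big)^2ds\ge2\pi^2 .
\]
Equality would give $|\Phi'|\equiv1$, making $\Omega$ a straight strip. Therefore $\mu>1$.

Let $u$ be as in the claim. The two functions $v_\pm(s+i\phi):=u(\pm e^{-s+i\phi})$ are subharmonic for $s>0$, and they vanish on $\partial\Omega\cap\{0<s<L\}$. Write $\xi:=\operatorname{Re}\Phi$ and set
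\[
\xi_1:=C_0+1,\qquad \xi_2:=\mu L-C_0-1,\qquad s_*:=L-\frac{2C_0+1+\log4}{\mu}.
\]
Let $u_*$ be the maximum of $u$ on $\{|x|\le e^{-s_*}\}$. The region $\{\xi_1\le\xi\le\xi_2\}$ lies in $\{0<s<L\}$, and its side $\{\xi=\xi_2\}$ lies in $\{s\ge s_*\}$. In a straight half-strip of width $\pi$, the harmonic measure of the short side is at most $2e^{-\tau}$ at distance $\tau$ from it. The maximum principle thus gives
\[
v_\pm\le2e^{-(\xi-\xi_1)}+2u_*e^{-(\xi_2-\xi)}\qquad\text{for }\xi_1\le\xi\le\xi_2 .
\]

On the cross-cut $\{s=s_*\}$ we have $\mu s_*-C_0\le\xi\le\xi_2-\log4$. The two images of this cross-cut cover the circle $|x|=e^{-s_*}$, on which $u_*$ is attained. For large $L$ we conclude that $u_*\le Ce^{-\mu L}+u_*/2$, where $C$ does not depend on $L$ or $u$. So $u_*\le2C\rho_1^\mu$, and \eqref{twist} holds once $L$ is large enough.

\smallskip
\emph{Step 2: many centers.} Let $\sigma\le1/32$, and let the $c_i$ be as in the statement. We claim that there is an absolute constant $C_1$ such that
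\begin{equation}\label{comb}
u\le C_1\sigma\quad\text{on each }D_\sigma(c_i)
\end{equation}
whenever $u:D_1\to[0,1]$ is subharmonic and vanishes on the real axis outside the intervals $[c_k-\sigma,c_k+\sigma]$, $1\le k\le N$.

Fix $i$, and consider
\[
b(x):=4\big((x_1-c_i)^2-x_2^2+|x_2|\big),\qquad |x_1-c_i|\le1,\quad |x_2|\le\tfrac12 .
\]
This function is nonnegative, $12$-Lipschitz, and harmonic off the real axis. It is at least $1$ where $|x_2|=\frac12$ or $|x_1-c_i|\ge\frac12$. Let $\delta$ be the maximum of $u-b$ on the square $\{|x_1-c_i|\le\frac12,\ |x_2|\le\frac12\}$, which lies in $D_1$.

If $\delta>0$, the maximum is attained at a point $p$ of the real axis, and $u\le b+\delta$ on $\overline{D_{4\sigma}(p)}$. The disc $D_{2\sigma}(p)$ contains a segment of length $\sigma/2$ on which $u=0$. The harmonic measure of that segment in $D_{4\sigma}(p)$, seen from $p$, is at least an absolute constant $q\in(0,1)$. Hence
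\[
b(p)+\delta=u(p)\le(1-q)\big(b(p)+48\sigma+\delta\big).
\]
So in all cases $\delta\le48\sigma/q$. Since $b\le12\sigma$ on $D_\sigma(c_i)$, this proves \eqref{comb}.

\smallskip
\emph{Step 3: conclusion.} Take $\rho_1$ and $g_1$ from Step 1 with $\eta:=1/(8C_1)$, and set
\[
\rho:=\sigma\rho_1,\qquad g(t):=\sum_{i=1}^N\sigma\,g_1\big((t-c_i)/\sigma\big).
\]
If $u$ is as in the theorem, then \eqref{comb} holds. Applying \eqref{twist} to the function $u(c_i+\sigma x)/(C_1\sigma)$ gives \eqref{lin}. Finally,
\begin{equation}\label{count}
N\ge1/(16\sigma),
\end{equation}
and $\rho_1$ does not depend on $\sigma$. So $N\rho^d\ge1$ when $\sigma$ is small enough.
\end{proof}

\section{Construction of the Boundary Curves}\label{S4}

We now use Theorems~\ref{pin} and \ref{decay} to prove the results stated in \S\ref{S1}. By a \emph{pattern} we mean a choice of $\varepsilon$ and $d$, the objects $\sigma,\rho,c_i,U,g$ supplied by Theorem~\ref{decay}, and a smooth function $\chi:\R\to[0,1]$ that is positive exactly on $U$. Given a pattern and $h>0$, put
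\begin{equation}\label{fh}
a:=\frac{\rho h}4,\qquad\lambda:=\frac a\varepsilon,\qquad f_h(t):=a\,\chi(t)\sin\frac t\lambda .
\end{equation}
The ratio $H:=h/\lambda=4\varepsilon/\rho$ does not depend on $h$. This is what makes Theorem~\ref{pin} applicable as $h\to0$. The error terms $h^2$ in the next statement are needed only for Theorem~\ref{sphere}.

\begin{proposition}\label{step}
For each pattern there is $h_*>0$ with the following property. Let $0<h\le h_*$, and let $T$ be $h$-flat, with boundary data $(G,F)$ satisfying
\begin{equation}\label{data}
G=g\ \text{ and }\ |F-f_he_1|\le h^2\ \text{ on }U,\qquad |F|\le a+h^2\ \text{ on }(-1,1).
\end{equation}
Then:
\begin{enumerate}
\item[(a)] $\Cyl_1\cap\Reg T$ contains a Kuratowski graph;
\item[(b)] for each $i$, the image of $T$ under $X\mapsto(X-(c_i,0,0))/\rho$ is $(h/2)$-flat.
\end{enumerate}
\end{proposition}

\begin{proof}
Conditions (i) and (ii) of Definition~\ref{flat} pass to the rescaled currents. Lemma~\ref{mass}, with $R=\frac12$, gives $\|T\|(\Cyl_\rho(c_i))\le8\rho^2$ for small $h$. So (b) reduces to the bound
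\begin{equation}\label{height}
|y|\le\rho h/2\quad\text{on }\spt T\cap\Cyl_\rho(c_i).
\end{equation}
Let $h_j\to0$, and let $T_j$ satisfy the hypotheses with $h=h_j$. It suffices to prove (a) and \eqref{height} for all large $j$. Write $a_j,\lambda_j$ for the numbers in \eqref{fh}, and put $\gamma_0:=\{(t,g(t)):t\in U\}\cap D_1$.

\smallskip
\emph{Step 1: blow-up at the scale of the oscillation.} Let $p_j\in\gamma_0$ converge to a point $(t_0,g(t_0))\in\gamma_0$. Let $S_j$ be the image of $T_j$ under $X\mapsto(X-(p_j,0))/\lambda_j$. In any fixed cylinder, and for large $j$, the support of $S_j$ lies in $\{|y|\le H\}$ and $\partial S_j$ is a $1$-Lipschitz graph. By \eqref{data}, along a subsequence these graphs converge locally uniformly to
\[
s\longmapsto\big(s,\ g'(t_0)s,\ \varepsilon\chi(t_0)\sin(s+\vartheta)e_1\big)
\]
for some $\vartheta\in\R$. Since $\lambda_j$ is a fixed multiple of $h_j$, the exponential term in \eqref{massbound} is $o(\lambda_j^2)$ when $R$ is fixed and $r=O(\lambda_j)$. Hence
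\[
\limsup_{j\to\infty}\|S_j\|(\Cyl_r(p))\le2\pi(r+2H)^2\qquad\text{for all }p,\ r .
\]
By Theorem~\ref{compact}, a subsequence converges to an area-minimizing current $S$. After a rotation of $\R^2$, this current satisfies \eqref{class} with $A=\varepsilon\chi(t_0)\in(0,\varepsilon]$.

There are two consequences, and both hold for the whole sequence because the argument applies to every subsequence. First, Theorem~\ref{pin}(b),(c) and Theorem~\ref{compact}(c) show that (a) holds for large $j$. Second, for every compact set $\gamma_1\subset\gamma_0$,
\begin{equation}\label{pinned}
\max\big\{|y|:(x,y)\in\spt T_j,\ x\in\gamma_1\big\}\le a_j+o(h_j).
\end{equation}
Indeed, suppose not. Then, for some $\eta>0$ and suitable centers $p_j\in\gamma_1$, a subsequence of the supports $\spt S_j$ contains points $(0,y_j)$ with $\varepsilon+\eta\le|y_j|\le H$. These points stay away from $\spt\partial S_j$. By Theorem~\ref{compact}(b) they accumulate at a point of $\spt S$, contrary to Theorem~\ref{pin}(a).

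\smallskip
\emph{Step 2: the limiting height is subharmonic.} Suppose that \eqref{height} fails along a subsequence, which we relabel. We may assume that there are an index $i$, unit vectors $\omega_j\in\R^m$, and points of $\spt T_j$ at which $\omega_j\cdot y>\rho h_j/2$, whose projections converge to some $x_*\in\overline{D_\rho(c_i)}$. For $x\in D_1$ define
\begin{gather*}
\ell_j(y):=\frac{\omega_j\cdot y-a_j}{h_j},\qquad
u_j(x):=\max\big\{\ell_j(y)_+:(x,y)\in\spt T_j\big\},\\
u(x):=\limsup_{j\to\infty,\ x'\to x}u_j(x').
\end{gather*}
The maximum is over a nonempty set, by Definition~\ref{flat}(ii). The function $u$ is upper semicontinuous, takes values in $[0,1]$, and satisfies
\begin{equation}\label{big}
u(x_*)\ge\rho/4 .
\end{equation}

To prove that $u$ is subharmonic, let $b$ be smooth, and suppose that $u-b$ has a strict maximum over a closed disc $B\subset D_1$ at its center $x_0$. We must show that $\Delta b(x_0)\ge0$. If $u(x_0)=0$, then $b$ has a local minimum at $x_0$, and we are done.

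Suppose that $u(x_0)>0$ and $\Delta b(x_0)<0$. Shrink $B$ so that $\Delta b<0$ on $B$. With $K$ as in Lemma~\ref{max}, set
\begin{equation}\label{phi}
\varphi_j(x,y):=\ell_j(y)-b(x)+K|y|^2 .
\end{equation}
Let $(x_j,y_j)$ maximize $\varphi_j$ over $\spt T_j\cap\Pi^{-1}(B)$. On this set $K|y|^2\le Kh_j^2\to0$. The definition of $u$ and the strictness of the maximum therefore give $x_j\to x_0$ and $\ell_j(y_j)\to u(x_0)>0$ along a subsequence. On the other hand, \eqref{data} gives $\ell_j\le h_j$ on $\spt\partial T_j\cap\Cyl_1$. So $(x_j,y_j)\notin\spt\partial T_j$ for large $j$ in the subsequence, which contradicts Lemma~\ref{max}.

\smallskip
\emph{Step 3: $u$ vanishes on $\gamma_0$.} Let $x_0\in\gamma_0$, and take a closed disc $B\subset D_1\cap(U\times\R)$ centered at $x_0$. Put $B^+:=B\cap\{x_2\ge g(x_1)\}$. Since $g$ is smooth, there is a closed disc $\overline{D_r(q)}$ that meets $B^+$ only at $x_0$. The function
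\[
b(x):=C\big(r^{-1}-|x-q|^{-1}\big)
\]
satisfies $\Delta b<0$ near $B^+$, is nonnegative on $B^+$, and vanishes at $x_0$. Choose $C$ so large that $b\ge1$ on $B^+\cap\partial B$.

Define $\varphi_j$ by \eqref{phi} with this $b$. No point of $\spt\partial T_j$ projects into the interior of $B^+$. By Lemma~\ref{max}, the maximum of $\varphi_j$ over $\spt T_j\cap\Pi^{-1}(B^+)$ is attained above $\partial B^+$. There $\varphi_j\le o(1)$, by \eqref{pinned} and the choice of $C$. So $u_j\le b+o(1)$ uniformly on $B^+$. The same argument applies below the graph of $g$, and hence $u(x_0)=0$.

Theorem~\ref{decay} now gives $u(x_*)\le\rho/8$, which contradicts \eqref{big}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Here $m=1$.

\smallskip
\emph{Step 1: the parameters.} For each $j\ge1$ fix a pattern with $\varepsilon=1/(6j)$ and $d=j/(j+1)$. Let $h_*(j)$ be a threshold for it as in Proposition~\ref{step}, valid for both $m=1$ and $m=2$. Decrease $h_*(j)$ so that $h_*(j)\le\rho/j$, and so that $|f_h'|\le2\varepsilon$ for $h\le h_*(j)$.

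Let $h_0\le h_*(1)$ be a small number, to be restricted once more in Step 3, and put $h_k:=2^{-k}h_0$. Choose a nondecreasing sequence $j(k)\to\infty$ such that $h_k\le h_*(j(k))$ for all $k\ge0$. This is possible because each pattern may be repeated until $h_k$ falls below the threshold of the next one. A subscript $k$ on $\varepsilon,\sigma,\rho,N,g$ will refer to the pattern $j(k)$. We write $f_k$ for the function in \eqref{fh} formed with this pattern and with $h=h_k$.

\smallskip
\emph{Step 2: the curve.} Put $r_0:=1$ and $r_{k+1}:=\rho_kr_k$. The only interval of generation $0$ is $(-1,1)$. An interval $I$ of generation $k$ has a center $c_I$ and half-length $r_k$. Its children are the $N_k$ intervals of half-length $r_{k+1}$ centered at the points $c_I+r_kc_i$, where the $c_i$ belong to the pattern $j(k)$. Their closures are disjoint and lie in the middle half of $I$. So the set $E_0$ of points that belong to an interval of every generation is compact. It contains $0$. Define
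\begin{equation}\label{GF}
(G,F)(t):=\sum_{k\ge0}\ \sum_{I\text{ of generation }k}r_k\,(g_k,f_k)\Big(\frac{t-c_I}{r_k}\Big).
\end{equation}

The term indexed by $I$ is smooth. It vanishes, together with its derivative, outside $I$ and on the children of $I$. Its derivative is bounded by $3\varepsilon_k\le\frac12$, and $\varepsilon_k\to0$. Hence the series converges in $C^1(\R)$. Its sum is $\frac12$-Lipschitz and vanishes with its derivative on $E_0$. Away from $E_0$ the series is locally finite, so the sum is smooth there. Since $r_{k+1}h_k$ decreases with $k$, we also have
\begin{equation}\label{amp}
|F|\le r_{k+1}h_k/4\quad\text{on each interval of generation }k .
\end{equation}

Fix, independently of $h_0$, a smooth closed immersed curve $\beta\subset\R^2$ shaped like a lima\c con with an inner loop, and flattened along part of that loop. Precisely, $\beta$ has a single double point, which is transversal and lies outside the square $[-2,2]^2$. It meets this square in the segment $[-2,2]\times\{0\}$, and its winding number is $2$ in the upper half of the square and $1$ in the lower half.

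Regard $\beta$ as a curve in $\R^2\times\{0\}$. Replace its portion over $[-1,1]$ by the graph of $(G,F)$. Remove the double point by lifting one strand with a smooth bump of height at most $h_0/2$ and slope at most $\frac12$, supported away from the square. The result is an embedded $C^1$ Jordan curve $\Gamma\subset\{|y|\le h_0/2\}$, whose length is at most twice that of $\beta$. It is smooth away from $E:=E_0\times\{(0,0)\}$.

\smallskip
\emph{Step 3: the induction.} Let $T$ be any minimizer for $\Gamma$. By the convex hull property, $|y|\le h_0$ on $\spt T$. The multiplicity of $\Pi_\#T$ is the winding number of the projected curve, so Definition~\ref{flat}(ii) holds. The mass of $T$ outside $\Cyl_1$ is at least the mass of $\Pi_\#T$ outside $D_1$. Hence \eqref{wall} gives
\[
\|T\|(\Cyl_1)\le2\pi+h_0\,\mathcal H^1(\Gamma)\le8,
\]
provided $h_0$ was chosen small in terms of $\beta$. Thus $T$ is $h_0$-flat.

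For $I$ of generation $k$, let $T_I$ be the image of $T$ under $X\mapsto(X-(c_I,0,0))/r_k$. By \eqref{GF} and \eqref{amp}, its boundary data satisfy \eqref{data} for the pattern $j(k)$ and $h=h_k$. Induction on $k$, using Proposition~\ref{step}, yields
\begin{equation}\label{all}
\begin{gathered}
T_I\text{ is $h_k$-flat, and }\ \Cyl_{r_k}(c_I)\cap\Reg T\ \text{ contains a Kuratowski graph,}\\
\text{for every interval $I$ of generation $k$ and every }k\ge0 .
\end{gathered}
\end{equation}

\smallskip
\emph{Step 4: properties (a)--(c).} Let $X_0=(t_0,0,0)\in E$, and apply \eqref{all} to the intervals containing $t_0$. We obtain Kuratowski graphs in $\Reg T$ within distance $3r_k$ of $X_0$. Each is compact and omits $X_0$, so infinitely many of them are pairwise disjoint. This proves (a), and shows that $X_0$ is singular. The points of $\Gamma\setminus E$ are regular by Theorem~\ref{HS}, which proves (b).

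Next, let $r_{k+1}/4<r\le r_k/4$, and let $I\ni t_0$ be of generation $k$. Since $t_0$ lies in the middle half of $I$, \eqref{all} gives
\[
|y|\le h_kr_k\le\frac{4h_k}{\rho_k}\,r\le\frac{4r}{j(k)}\qquad\text{on }\spt T\cap\Cyl_r(t_0).
\]
Lemma~\ref{mass}, applied to $T_I$ with $R=\frac12$, then gives $\|T\|(\Cyl_r(t_0))\le Cr^2$. Here we have used $e^{-1/(4h)}\le Ch^2$. So every sequence of blow-ups of $T$ at $X_0$ has a subsequence converging to a locally integral current supported in $\R^2\times\{0\}$. Such a limit equals its own projection. That projection is $\mathbf P$, because $G(t_0)=G'(t_0)=0$. This proves (c).

\smallskip
\emph{Step 5: the dimension of $E$.} There are $n_k:=N_0\cdots N_{k-1}$ intervals of generation $k$. Let $\nu$ be the probability measure on $E_0$ that gives each of them mass $1/n_k$. Fix $d\in(0,1)$. Since $N_k\rho_k^d\ge1$ for large $k$, we have $1/n_k\le C_dr_k^d$ for all $k$.

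Let $J$ be an interval with $r_{k+1}\le|J|<r_k$. It meets at most two intervals of generation $k$, and at most $2+|J|/(4\sigma_kr_k)$ children of each. By \eqref{count},
\[
\nu(J)\le\frac4{n_{k+1}}+\frac{8|J|}{r_kn_k}\le C_d\big(4r_{k+1}^d+8|J|r_k^{d-1}\big)\le12\,C_d|J|^d .
\]
The mass distribution principle gives $\dim_{\mathcal H}E\ge d$. Hence $\dim_{\mathcal H}E=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $T$ be as in Theorem~\ref{main}. The product $T\times\cur{\R^{n-2}}$ is area-minimizing, as one sees by slicing a competitor with the projection onto $\R^{n-2}$. Its boundary is $\Gamma\times\R^{n-2}$. Suppose that a $C^1$ hypersurface contains the support of the product near a boundary point. Then it is tangent to the factor $\R^{n-2}$, and so it meets the slice parallel to $\R^3$ through that point in a $C^1$ surface. The boundary singular set is therefore $E\times\R^{n-2}$, which has dimension $n-1$.
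\end{proof}

\begin{proof}[Proof of Theorem~\ref{sphere}]
Now $m=2$. Let $\Gamma\subset\R^3$ be the curve constructed above. For $R$ large, put
\[
w(X):=R-\sqrt{R^2-|X|^2},\qquad\widetilde\Gamma:=\{(X,w(X)):X\in\Gamma\}.
\]
This is an embedded $C^1$ Jordan curve on a sphere of radius $R$ in $\R^4$, and it passes through the origin. Take $R\ge2/h_0^2$ so large that $w\le h_0/2$ and $|\nabla w|\le\frac14$ on a ball containing $\Gamma$. Then the length of $\widetilde\Gamma$ is still at most twice that of $\beta$. As in Step 3 above, every minimizer $T$ for $\widetilde\Gamma$ is $h_0$-flat.

We follow only the intervals $I_k:=(-r_k,r_k)$, each of which is a child of the preceding one. On the arc of $\Gamma$ over $I_k$ we have $|X|^2\le2r_k^2$. Since $w\le|X|^2/R$ and $r_k\le4^{-k}$, on that arc
\[
0\le\frac{w}{r_k}\le\frac{2r_k}{R}\le4^{-k}h_0^2=h_k^2 .
\]
So the boundary data of the rescaled current $T_{I_k}$ satisfy \eqref{data} with $h=h_k$. Proposition~\ref{step} now gives \eqref{all} for all the intervals $I_k$. As in Step 4, the origin is a singular point, $\Reg T$ has infinite genus in each of its neighborhoods, and the tangent cone there is $\mathbf P$. By Theorem~\ref{compact}(a), the density there is $3/2$. A translation and a dilation place $\widetilde\Gamma$ on the unit sphere.
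\end{proof}

\appendix
\section{Auxiliary Results from Geometric Measure Theory}\label{App}

We record here the known results used above. Away from $\spt\partial T$, an area-minimizing current $T$ induces a stationary integral varifold, whose density is at least $1$ at every point of its support. If $T$ has compact support, then $\spt T$ lies in the convex hull of $\spt\partial T$. For these facts, and for slicing and the homotopy formula, see \cite{S}.

In the next statement, part (a) combines the Federer--Fleming compactness theorem with \cite[Theorem~34.5]{S}. Part (b) follows from the monotonicity formula, and part (c) from Allard's interior regularity theorem \cite{A72}.

\begin{theorem}\label{compact}
Let $S_j$ be area-minimizing $2$-currents in $\R^{2+m}$ such that the masses of $S_j$ and $\partial S_j$ are locally uniformly bounded.
\begin{enumerate}
\item[(a)] Along a subsequence, $S_j$ converges weakly to an area-minimizing current $S$, and $\|S_j\|\to\|S\|$ as Radon measures.
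\item[(b)] Along that subsequence, if points $X_j\in\spt S_j$ converge to $X$ and their distances from $\spt\partial S_j$ are bounded below, then $X\in\spt S$.
\item[(c)] Let $Y\subset\Reg S$ be a compact set on which $S$ has multiplicity one, and whose distances from $\spt\partial S_j$ are bounded below. Then, for large $j$ in the subsequence, $\spt S_j$ coincides in a fixed neighborhood of $Y$ with a single smooth normal graph over $\spt S$. These graphs converge to $\spt S$ in $C^1$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Fleming \cite{F62}, Schoen \cite{Sc}]\label{interior}
Let $S$ be an area-minimizing $2$-current in $\R^3$. Then $\spt S\setminus\spt\partial S$ is a smooth, embedded, oriented, stable minimal surface, on which the multiplicity is locally constant. The norm of its second fundamental form at $X$ is at most $C/\operatorname{dist}(X,\spt\partial S)$, where $C$ is an absolute constant.
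\end{theorem}

\begin{theorem}[Hardt--Simon \cite{HS}]\label{HS}
Let $S$ be an area-minimizing $2$-current in $\R^3$. Suppose that, near a point $X\in\spt\partial S$, the boundary $\partial S$ is an embedded $C^{1,\alpha}$ arc of multiplicity one, with $\alpha>0$. Then, near $X$, the set $\spt S$ is contained in an oriented embedded $C^1$ surface $\Sigma$. For some integer $Q\ge1$, the current $S$ has multiplicities $Q$ and $Q-1$ on the two sides of the arc in $\Sigma$.
\end{theorem}

When $Q\ge2$, the current $\cur\Sigma$ is locally a part of $S$, so $\Sigma$ is a minimal surface across the arc.

\begin{thebibliography}{99}

\bibitem{A72} W.~K. Allard, On the first variation of a varifold, \emph{Ann. of Math.} \textbf{95} (1972), 417--491.

\bibitem{A75} W.~K. Allard, On the first variation of a varifold: boundary behavior, \emph{Ann. of Math.} \textbf{101} (1975), 418--446.

\bibitem{BCGJ} C.~J. Bishop, L. Carleson, J.~B. Garnett, and P.~W. Jones, Harmonic measures supported on curves, \emph{Pacific J. Math.} \textbf{138} (1989), 233--236.

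\bibitem{B} T. Bourni, Allard-type boundary regularity for $C^{1,\alpha}$ boundaries, arXiv:1008.4728.

\bibitem{DL} C. De Lellis, The regularity theory for the area functional (in geometric measure theory), arXiv:2110.11324.

\bibitem{DDH} C. De Lellis, G. De Philippis, and J. Hirsch, Nonclassical minimizing surfaces with smooth boundary, \emph{J. Differential Geom.} \textbf{122} (2022), 205--222.

\bibitem{DDHM} C. De Lellis, G. De Philippis, J. Hirsch, and A. Massaccesi, On the boundary behavior of mass-minimizing integral currents, \emph{Mem. Amer. Math. Soc.} \textbf{291} (2023).

\bibitem{DNS} C. De Lellis, S. Nardulli, and S. Steinbr\"uchel, An Allard-type boundary regularity theorem for $2d$ minimizing currents at smooth curves with arbitrary multiplicity, arXiv:2111.02991.

\bibitem{DS} F. Duzaar and K. Steffen, Optimal interior and boundary regularity for almost minimizers to elliptic variational integrals, \emph{J. Reine Angew. Math.} \textbf{546} (2002), 73--138.

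\bibitem{FF} H. Federer and W.~H. Fleming, Normal and integral currents, \emph{Ann. of Math.} \textbf{72} (1960), 458--520.

\bibitem{F56} W.~H. Fleming, An example in the problem of least area, \emph{Proc. Amer. Math. Soc.} \textbf{7} (1956), 1063--1074.

\bibitem{F62} W.~H. Fleming, On the oriented Plateau problem, \emph{Rend. Circ. Mat. Palermo} \textbf{11} (1962), 69--90.

\bibitem{Fl} I. Fleschler, Allard-type regularity theory for area minimizing currents at boundaries with arbitrary multiplicity, arXiv:2409.00820.

\bibitem{FR} I. Fleschler and R. Resende, On the regularity of area minimizing currents at boundaries with arbitrary multiplicity, arXiv:2410.04566.

\bibitem{HS} R. Hardt and L. Simon, Boundary regularity and embedded solutions for the oriented Plateau problem, \emph{Ann. of Math.} \textbf{110} (1979), 439--486.

\bibitem{Sa} O. Savin, Viscosity solutions and the minimal surface system, in \emph{Nonlinear Analysis in Geometry and Applied Mathematics, Part 2}, International Press, 2018.

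\bibitem{Sc} R. Schoen, Estimates for stable minimal surfaces in three-dimensional manifolds, in \emph{Seminar on Minimal Submanifolds}, Ann. of Math. Stud. 103, Princeton University Press, 1983, 111--126.

\bibitem{S} L. Simon, \emph{Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. 3, Australian National University, 1983.

\bibitem{W} B. White, The maximum principle for minimal varieties of arbitrary codimension, \emph{Comm. Anal. Geom.} \textbf{18} (2010), 421--432.

\end{thebibliography}

\end{document}
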